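# Langlands–Shahidi factors and the local Langlands correspondence for general linear groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a quasi-split group over a $p$-adic field of characteristic zero, and $M$ a Levi subgroup built from general linear groups. All the Langlands–Shahidi factors attached to $M$ are shown to be the Artin factors given by the local Langlands correspondence, root numbers included. This settles the exterior cube of $GL_6$, $GL_7$ and $GL_8$, together with the other cases of this kind in the exceptional groups. For an arbitrary Levi subgroup, the equality is proved at every finite place for generic cusp forms having a suitable Galois representation.

## Introduction

The decomposition of a representation induced from a discrete series, as carried out by Goldberg [10] for the similitude groups, rests on two pieces of local information. The zeros of the Plancherel measures determine the $R$-group. The normalization of the intertwining operators determines how its characters label the components, and hence the signs in the relations among elliptic characters. For generic inducing data, Shahidi [25] expressed both through factors $\gamma(s,\sigma,r_i,\psi)$. Langlands' conjectures predict that
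$$\gamma(s,\sigma,r_i,\psi)=\gamma(s,r_i\circ\varphi,\psi),\tag{$*$}$$
where $\varphi$ is the parameter of $\sigma$ and the right side is an Artin factor. In the Plancherel measure each factor is multiplied by its dual, and the root numbers cancel. The normalization requires all of $(*)$.

When $M$ is built from general linear groups, $\varphi$ is provided by [11,12], and $(*)$ has been studied one representation at a time. For Rankin–Selberg products it follows from [11,12,24]. Kim and Shahidi [17] treated the symmetric cube of $GL_2$ and certain triple products. For the exterior and symmetric squares, Henniart [13] proved $(*)$ up to a root of unity, and Cogdell, Shahidi and Tsai [6] removed the ambiguity. Their method was extended to Asai factors by Shankman [27] and to twisted squares by She [28]. Henniart and Lomelí [14] treated the Asai cube and formulated the general problem. The exterior cubes are singled out in [6]. Recently Deng and She [8] proved that the exterior cube factor of $GL_6$ is stable under highly ramified twists. For the analogue of $(*)$ over function fields, see [9].

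Here we prove $(*)$ for every quasi-split group, every Levi subgroup of linear type, every $r_i$, and every $p$ (cf. Definition 4.1 and Theorem 4.5). The equality of the $L$- and $\varepsilon$-factors follows. Consequently, Shahidi's normalization of the intertwining operators is the one given by the Artin factors (cf. Corollary 4.6).

Stability alone does not give these results by the method of [6]. That method ends with Brauer's theorem, and so uses the analytic factors of $\Lambda^2$ in arbitrarily large dimension. No such factors are available for $\Lambda^3$ beyond dimension eight. Instead, we embed $\sigma$ in a conjugate self-dual cusp form over a CM field, with weight so general that $r_i$ applied to its Galois representation has distinct Hodge–Tate numbers. The potential automorphy theorem of Patrikis and Taylor [21] then supplies a second functional equation, which we compare with Shahidi's. The comparison works for any Levi subgroup (cf. Theorem 3.1). The use of highly ramified twists to isolate one place goes back to Deligne [7], and is also used in [6].

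This requires the stability of the analytic factors, a problem posed in [26] and solved in a number of cases by means of partial Bessel functions [5,6,8,27,28]. Section 2 proves what we need by a different argument. It uses vectors localized at a point of the Lie algebra, as in Howe [15], Rodier [22], and Nelson and Venkatesh [20].

We do not prove $(*)$ for supercuspidal representations of Levi subgroups having a unitary factor or a factor not of type $A$.

## Section 1. Preliminaries

Let $F$ be a finite extension of $\mathbb Q_p$, with uniformizer $\varpi$ and residue field of order $q$. Let $\psi$ be a non-trivial character of $F$. Uniformizers correspond to geometric Frobenius elements under class field theory. In local arguments we use the same letter for a group and its $F$-points, and Gothic letters for Lie algebras.

Let $G$ be connected, reductive and quasi-split over $F$, with a fixed splitting and Borel subgroup $B=TU$. The splitting and $\psi$ define a generic character of $U$, also denoted by $\psi$. Let $P=MN$ be a standard maximal parabolic subgroup, with opposite $\bar P=M\bar N$. Write $U_M=U\cap M$, let $\bar U_M$ be its opposite, and let $Z$ be the center of $M$. We denote by $X(M)_F$ the group of $F$-rational characters of $M$.

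The adjoint action of ${}^LM$ on ${}^L\mathfrak n$ is $r_1\oplus\dots\oplus r_m$. The weights of $r_i$ are the coroots $\beta^\vee$ of $N$ in which the simple coroots of $N$ occur $i$ times in all. Each has multiplicity one. For $\xi\in X(M)_F$, the integer $\langle\xi,\beta^\vee\rangle$ is constant on $r_i$. We call it the *degree* of $\xi$ on $r_i$. It is $i$ times the degree on $r_1$.

If $M$ is not maximal, each reduced root of its split component defines a Levi subgroup in which $M$ is maximal. A direct sum of the resulting representations $r_i$ will be called an *LS representation* of ${}^LM$. Its factors are by definition the products of those of its summands.

Let $\sigma$ be an irreducible $\psi$-generic representation of $M$, with Whittaker functional $\lambda$ and central character $\omega_\sigma$. Let $\chi_s=|\tilde\alpha|^s$, where $\tilde\alpha$ is the rational multiple of $\det\operatorname{Ad}_{\mathfrak n}$ of degree one on $r_1$. Let $\dot w$ be the standard representative of the longest Weyl element modulo that of $M$. Then $\dot w^{-1}U\dot w=U_M\bar N$, and the character $\psi_1(u)=\psi(\dot wu\dot w^{-1})$ of this group agrees with $\psi$ on $U_M$. For $f\in\operatorname{Ind}_P^G(\sigma\chi_s)$ and $\phi\in\operatorname{Ind}_{\bar P}^G(\sigma\chi_s)$, set
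$$Jf(g)=\int_{\bar N}f(\bar ng)\,d\bar n,$$
$$\Lambda_1(f)=\int_{\bar N}\lambda(f(\bar n))\bar\psi_1(\bar n)\,d\bar n,\qquad \Lambda_2(\phi)=\int_N\lambda(\phi(n))\bar\psi(n)\,dn .$$
The first integral converges for large $\operatorname{Re}s$, and the other two are principal values. Writing $g\cdot\phi$ for right translation, we have
$$\Lambda_1(f)=C(s,\sigma)\,\Lambda_2(\dot w\cdot Jf).\tag{1.1}$$
Up to a value of $\omega_\sigma$, the rational function $C(s,\sigma)$ of $q^{-s}$ is the local coefficient of [23].

**Theorem 1.1 (Shahidi [25, Theorem 3.5 and Proposition 4.1]; see also [16] and [13, §2]).** *The factors $\gamma(s,\sigma,r_i,\psi)$ have the following properties.*

(a) *The product $\prod_i\gamma(is,\sigma,r_i,\psi)$ equals $C(s,\sigma)$, up to a non-zero factor depending on $\sigma$ only through $\omega_\sigma$. For $i\ge2$, the factor $\gamma(s,\sigma,r_i,\psi)$ is the first factor of another quasi-split group having $M$ as a maximal Levi subgroup. For that group the adjoint action has fewer than $m$ pieces, the first being $r_i$.*

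(b) *If $\sigma$ embeds in a representation induced from a generic representation $\sigma_1$ of a Levi subgroup $M_1$, then $\gamma(s,\sigma,r_i,\psi)=\gamma(s,\sigma_1,r_i|_{{}^LM_1},\psi)$.*

(c) *If $\sigma$ is a subquotient of the principal series of a character $\mu$ of $T$, with parameter $\varphi_\mu$, then $\gamma(s,\sigma,r_i,\psi)=\gamma(s,r_i\circ\varphi_\mu,\psi)$.*

(d) *If $\xi$ has degree $d$ on $r_i$, then twisting $\sigma$ by $|\xi|^t$ replaces $s$ by $s+dt$. Replacing $\psi(x)$ by $\psi(bx)$, with $b$ close to $1$, has no effect.*

(e) *Suppose $G$ and $P$ are defined over a number field $k$, and $\Psi$ is a non-trivial character of $\mathbb A_k/k$. Let $\Pi$ be a globally $\Psi$-generic cuspidal representation of $M(\mathbb A_k)$. If the finite set $S$ contains the infinite places and those where $G$, $\Pi$ or $\Psi$ is ramified, then*
$$L^S(s,\Pi,r_i)=\prod_{w\in S}\gamma(s,\Pi_w,r_i,\Psi_w)\cdot L^S(1-s,\tilde\Pi,r_i).\qquad\square$$

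The $\gamma$-factor of a Weil–Deligne representation depends only on the semisimplification of the underlying representation of $W_F$.

**Theorem 1.2 (Deligne [7, Lemme 4.16]).** *If $V$ and $V'$ have the same dimension and determinant, then $\gamma(s,V\otimes\nu,\psi)=\gamma(s,V'\otimes\nu,\psi)$ for all sufficiently ramified characters $\nu$.* $\square$

Now let $k$ be an imaginary CM field, with maximal totally real subfield $k^+$ and absolute Galois group $G_k$. Let $\epsilon$ be the cyclotomic character. We use weakly compatible systems $\mathcal R$ of $\ell$-adic representations of $G_k$ as in [21, §1], with coefficients in a number field inside $\mathbb C$. Such a system is *regular* if its Hodge–Tate numbers at each embedding of $k$ are distinct. It is *pure* if its Frobenius eigenvalues are Weil numbers of a fixed weight.

We call $\mathcal R$ *odd polarizable* if each member $R$ carries a non-degenerate symmetric form with
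$$\langle R(g)x,R(cgc)y\rangle=\mu(g)\langle x,y\rangle,\qquad g\in G_k.\tag{1.2}$$
Here $c$ is a complex conjugation, and $\mu$ runs through a compatible system of characters of $G_{k^+}$ taking the value $-1$ on every complex conjugation. This is the condition "totally odd, polarized" of [2, §2.1].

**Theorem 1.3 ([2, Theorem 2.1.1], [4]; see [21, §1]).** *Let $\Pi$ be a regular algebraic, conjugate self-dual, cuspidal representation of $GL_n(\mathbb A_k)$. There is a regular compatible system, pure of weight $n-1$, whose Frobenius-semisimple Weil–Deligne representation at each finite place $w$ is $\operatorname{rec}(\Pi_w|\det|^{(1-n)/2})$. It satisfies (1.2) with $\mu|_{G_k}=\epsilon^{1-n}$. If $\Pi$ has weight $(a_{\iota,i})$, its Hodge–Tate numbers at $\iota$ are $a_{\iota,i}+n-i$.* $\square$

**Theorem 1.4 (Patrikis–Taylor [21, Corollary 2.2]).** *Suppose $\mathcal R$ is pure, regular and odd polarizable. Then it has a Weil–Deligne representation $\mathcal R_w$, independent of $\ell$, at each finite place $w$. Its partial $L$-functions are meromorphic on $\mathbb C$. If $\mathcal R$ and $\Psi$ are unramified outside a finite set $S$ of finite places, then*
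$$L^S(s,\mathcal R)=\gamma_\infty(s)\prod_{w\in S}\gamma(s,\mathcal R_w,\Psi_w)\cdot L^S(1-s,\mathcal R^\vee),$$
*where $\gamma_\infty$ depends only on $\Psi$ and the Hodge–Tate numbers.* $\square$

## Section 2. Highly Ramified Twists

Fix $\xi\in X(M)_F$ of non-zero degree on $r_1$. For a character $\nu$ of $F^\times$, put $\sigma_\nu=\sigma\otimes(\nu\circ\xi)$. We show that, for highly ramified $\nu$, both sides of (1.1) can be computed on one vector without knowing more of $\sigma$ than $\omega_\sigma$.

Choose a non-degenerate invariant symmetric form $(\ ,\ )$ on $\mathfrak g$. For $H\in\mathfrak u$ we have $\psi(\exp H)=\psi((e,H))$, where $e$ is a sum of non-zero root vectors, one for each negative simple root. Write
$$e=e_M+e',\qquad \operatorname{Ad}(\dot w^{-1})e=e_M+e'',$$
with $e'\in\bar{\mathfrak n}$, $e''\in\mathfrak n$, and $e_M\in\bar{\mathfrak u}_M$ regular nilpotent in $\mathfrak m$.

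Fix a small ideal of $F$ on which $\exp$ is a homomorphism. On this ideal $\nu(\exp x)=\psi(bx)$ for some $b\in F$, and $|b|$ tends to infinity with the conductor of $\nu$. Write $b=a^2b_0$, with $b_0$ in a fixed finite set of representatives for $F^\times/F^{\times2}$. We may treat each $b_0$ separately, so we regard it as fixed. Put $|a^2|=q^h$.

Define $X\in\mathfrak m$ by $(X,H)=b_0\,d\xi(H)$ for $H\in\mathfrak m$. Then $X$ is central in $\mathfrak m$, and no root of $N$ vanishes on it. Thus its centralizer in $G$ is $M$. Set
$$Y=X+e_M,\qquad Y_1=Y+e''.$$

**Lemma 2.1.** *There are $y,n_0\in N$, $\bar n_0\in\bar N$ and $m_0\in U_MZ\bar U_M$ such that $Y_1=\operatorname{Ad}(y)Y$ and $n_0\dot w=\bar n_0m_0y^{-1}$.*

*Proof.* Since $\operatorname{ad}Y$ is invertible on $\mathfrak n$ and on $\bar{\mathfrak n}$, there are $y\in N$ and $\bar y\in\bar N$ with $\operatorname{Ad}(y)Y=Y_1$ and $\operatorname{Ad}(\bar y)Y=X+e$. The elements $\operatorname{Ad}(\dot w)Y_1$ and $X+e$ are conjugate, and both lie in $e+\mathfrak b$. By Kostant's theorem [18, Theorem 1.2], a unique element $u$ of $U$ carries the first to the second. By uniqueness, $u$ is rational over $F$.

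Thus $x=\bar y^{-1}u\dot wy$ centralizes $Y$. The centralizer of $Y$ is that of $e_M$ in $M$, which is contained in $Z\bar U_M$. Write $u=u_Mn_0$, with $u_M\in U_M$ and $n_0\in N$. Then $n_0\dot wy=u_M^{-1}\bar yx\in\bar N\,u_M^{-1}x$, and we take $m_0=u_M^{-1}x$. $\square$

Choose a lattice $L\subset\mathfrak g$ which is the sum of its intersections with $\bar{\mathfrak n}$, $\bar{\mathfrak u}_M$, $\mathfrak t$, $\mathfrak u_M$ and $\mathfrak n$. Put $L_j=\varpi^jL$, and take $j=\lceil 2h/3\rceil$. For large $h$, the set $K=\exp L_j$ is a compact open subgroup, with the Iwahori factorizations corresponding to these summands. Since $2j-h\to\infty$, the Campbell–Hausdorff formula shows that
$$\theta(\exp H)=\psi\big(a^2(Y_1,H)\big),\qquad H\in L_j,$$
is a character of $K$.

**Lemma 2.2.** *Let $K_0$ be a compact open subgroup of $M$, and $\mathcal U$ an open neighborhood of $1$ in $G$. The following holds for all large $h$. If $\sigma$ has a non-zero $K_0$-fixed vector, and $\phi\in\operatorname{Ind}_{\bar P}^G(\sigma_\nu\chi_s)$ transforms under $K$ by $\theta$, then $\phi$ is supported in $\bar Pn_0\dot w\,\mathcal U$.*

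*Proof.* Suppose not. Then there is a sequence of data with $h\to\infty$, and of points $g\notin\bar Pn_0\dot w\,\mathcal U$ with $\phi(g)\neq0$. Since $\bar P\backslash G$ is compact, we may assume that $g$ converges to some $g_\infty$. Choose a constant $j_0$ with $\operatorname{Ad}(g^{-1})L_{j+j_0}\subset L_j$ throughout the sequence. Write $Y'=\operatorname{Ad}(g)Y_1$, with components $Y'_{\bar{\mathfrak n}}$, $Y'_{\mathfrak m}$ and $Y'_{\mathfrak n}$. For $H\in\bar{\mathfrak p}\cap L_{j+j_0}$, we have
$$\sigma_\nu(\exp H)\phi(g)=\psi\big(a^2(Y',H)\big)\phi(g),$$
where $\bar N$ acts trivially on the left. Taking $H\in\bar{\mathfrak n}$ gives $Y'_{\mathfrak n}=O(q^{j-h})$, which tends to $0$.

Taking $H\in\mathfrak m$, we see that $K'=\exp(\mathfrak m\cap L_{j+j_0})$ has an eigenvector in $\sigma$ with character
$$\theta'(\exp H)=\psi\big(a^2(Y'_{\mathfrak m}-X,H)\big).$$
The space of $\sigma$ is spanned by the translates of a $K_0$-fixed vector. One of these has a non-zero projection to the $\theta'$-eigenspace. Hence $\theta'$ is trivial on $K'\cap xK_0x^{-1}$ for some $x\in M$.

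Fix a lattice $L'\subset\mathfrak m$ with $\exp L'\subset K_0$. The annihilator of an intersection of two lattices is the sum of their annihilators. Therefore
$$Y'_{\mathfrak m}-X=E+\operatorname{Ad}(x)E',\qquad E=O(q^{j-h}),\quad E'=O(q^{-h}).$$
If $Q$ is a homogeneous $M$-invariant polynomial of positive degree on $\mathfrak m$, then $Q(Y'_{\mathfrak m}-X-E)=Q(E')$ tends to $0$.

Passing to the limit, we obtain $\operatorname{Ad}(g_\infty)Y_1\in X+e_0+\bar{\mathfrak n}$, with $e_0\in\mathfrak m$ nilpotent. Such an element is $\bar N$-conjugate to $X+e_0$, so its semisimple part lies in $\operatorname{Ad}(\bar N)X$. By Lemma 2.1, that semisimple part is also $\operatorname{Ad}(g_\infty y)X$. Since the centralizer of $X$ is $M$, we get $g_\infty\in\bar Py^{-1}=\bar Pn_0\dot w$. This contradicts the choice of the points $g$. $\square$

**Proposition 2.3.** *If $\sigma$ and $\sigma'$ are irreducible, $\psi$-generic, and have the same central character, then $C(s,\sigma_\nu)=C(s,\sigma'_\nu)$ for all sufficiently ramified $\nu$.*

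*Proof.* Choose $v_0$ in the space of $\sigma$ with $\lambda(v_0)=1$. Make the same choice for $\sigma'$, and let $K_0$ fix both vectors. We carry out the construction below for both representations, and call a quantity *common* if it is the same for the two. We take $\operatorname{Re}s$ large. No condition on $h$ will depend on $s$.

We first rescale (1.1). Let $t\in T$ be the value at $a$ of the sum of the positive coroots, so that $\alpha(t)=a^2$ for each simple root $\alpha$. Then $t_1=\dot w^{-1}t\dot w$ lies in $tZ$. Put
$$\lambda^a=\lambda\circ\sigma(t),\qquad\psi^a(u)=\psi(tut^{-1}),\qquad\psi_1^a(u)=\psi_1(t_1ut_1^{-1}).$$
Define $\Lambda^a_1$ and $\Lambda^a_2$ using these in place of $\lambda$, $\psi$ and $\psi_1$. Apply (1.1) for $\sigma_\nu$ to $t_1\cdot f$, use $\dot wt_1=t\dot w$, and change variables. We obtain
$$\Lambda^a_1(f)=A\,C(s,\sigma_\nu)\,\Lambda^a_2(\dot w\cdot Jf).\tag{2.1}$$
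Here $A$ is a product of modulus factors, values of $(\nu\circ\xi)\chi_s$, and a value of $\omega_\sigma$. Thus $A$ is non-zero and common.

Next let $v_a=\sigma(t)^{-1}v_0$ and $W(x)=\lambda^a(\sigma(x)v_a)$. The set $\Omega=U_MZ(T\cap K_0)\bar U_M$ is open in $M$, and contains $1$ and $m_0$. If $x=uzt'\bar u\in\Omega$ and $t\bar ut^{-1}\in K_0$, then
$$W(x)=\psi^a(u)\,\omega_\sigma(z).\tag{2.2}$$
Conjugation by $t$ contracts $\bar U_M$ as $h\to\infty$. So $W$ is common on any given compact subset of $\Omega$, once $h$ is large.

We now define the test vector. The character $\theta$ is trivial on $K\cap N$, equals $\psi^a_1$ on $K\cap U_M\bar N$, and equals $\nu\circ\xi$ on $K\cap T\bar U_M$. Let $\theta_0=\theta\cdot(\nu\circ\xi)^{-1}$ on $K\cap M$, and put
$$v=\int_{K\cap M}\theta_0(k)^{-1}\sigma(k)v_a\,dk,$$
using the measure of total mass one. By (2.2), $W=\theta_0$ on $K\cap M$, and so $\lambda^a(v)=1$. There is a unique $f\in\operatorname{Ind}_P^G(\sigma_\nu\chi_s)$ which is supported on $PK$ and satisfies $f(k)=\theta(k)v$ for $k\in K$. Since $\bar N\cap PK=\bar N\cap K$, we have
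$$\Lambda_1^a(f)=\operatorname{vol}(\bar N\cap K).$$
This is non-zero and common.

It remains to consider
$$\Lambda_2^a(\dot w\cdot Jf)=\int_N\int_{\bar N}\lambda^a\big(f(\bar nn\dot w)\big)\,\bar\psi^a(n)\,d\bar n\,dn.\tag{2.3}$$
In what follows, "near" means within any preassigned neighborhood, once $h$ is large. The function $Jf$ transforms under $K$ by $\theta$. The map $n\mapsto\bar Pn\dot w$ is an open embedding of $N$ in $\bar P\backslash G$. Hence, by Lemma 2.2, the outer integral may be restricted to a compact neighborhood of $n_0$, common to $\sigma$ and $\sigma'$, on which $n$ is near $n_0$.

Put $p_0=m_0y^{-1}\in P$. By Lemma 2.1, $n\dot w=\bar n_0p_0g_1$ with $g_1$ near $1$. If $f(\bar nn\dot w)\ne0$, then
$$\bar n\bar n_0\in PKg_1^{-1}p_0^{-1}=P\,(p_0Kg_1^{-1}p_0^{-1}).$$
Since $\bar N$ embeds as an open subset of $P\backslash G$, the element $\bar n\bar n_0$ is near $1$. Thus $\bar nn\dot w=pk$, with $k\in K$ and $p\in P$ near $p_0$. The Levi component $x$ of $p$ is near $m_0$. Up to a common factor, $\lambda^a(f(pk))$ equals
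$$\lambda^a(\sigma(x)v)=\int_{K\cap M}\theta_0(k')^{-1}W(xk')\,dk'.$$
The points $xk'$ lie in a fixed compact neighborhood of $m_0$ in $\Omega$. So this integral, and therefore (2.3), is common.

Now (2.1) shows that $C(s,\sigma_\nu)$ is common for large $\operatorname{Re}s$. Since it is rational in $q^{-s}$, it is common for all $s$. $\square$

Let $r$ be an LS representation. The sum $\zeta_r$ of its weights is an $F$-rational cocharacter of $Z$. Let $\delta_r$ be the determinant of the restriction of $r$ to $W_F\subset{}^LM$. For every character $\mu$ of $T$,
$$\det(r\circ\varphi_\mu)=(\mu\circ\zeta_r)\,\delta_r.\tag{2.4}$$

**Corollary 2.4.** *Let $M$ be any standard Levi subgroup, and $r$ an LS representation on which $\xi$ has a single degree $d\ne0$. Let $V$ be a Weil–Deligne representation with $\dim V=\dim r$ and $\det V=(\omega_\sigma\circ\zeta_r)\delta_r$. Then, for all sufficiently ramified $\nu$,*
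$$\gamma(s,\sigma_\nu,r,\psi)=\gamma(s,V\otimes\nu^d,\psi).$$

*Proof.* We first claim that $\gamma(s,\sigma_\nu,r,\psi)=\gamma(s,\sigma'_\nu,r,\psi)$ for $\sigma'$ and $\nu$ as in Proposition 2.3. We may assume that $M$ is maximal and $r=r_i$, and we use induction on $m$. For $i\geq2$, the claim follows from the second part of Theorem 1.1(a). It then follows for $i=1$ from the first part and Proposition 2.3.

Extend $\omega_\sigma$ to a character $\mu$ of $T$, and let $\sigma'$ be the $\psi$-generic subquotient of the principal series of $\mu$. By Theorem 1.1(c), $\gamma(s,\sigma'_\nu,r,\psi)=\gamma(s,(r\circ\varphi_\mu)\otimes\nu^d,\psi)$. Since $F$ has characteristic zero, the conductor of $\nu^d$ tends to infinity with that of $\nu$. Now apply (2.4) and Theorem 1.2. $\square$

## Section 3. Comparison of Functional Equations

The next result places no condition on the type of $M$. It also assumes nothing about the Galois representation at the ramified places.

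**Theorem 3.1.** *Let $k$ be an imaginary CM field, $G$ a quasi-split group over $k$, and $P=MN$ a maximal parabolic subgroup. Let $r$ be one of the $r_i$, and $\Pi$ a globally $\Psi$-generic cuspidal representation of $M(\mathbb A_k)$. Suppose $\mathcal R$ is a pure, regular, odd polarizable weakly compatible system such that $L(s,\mathcal R_w)=L(s,\Pi_w,r)$ for almost all $w$. Then, at every finite place $v$,*
$$\gamma(s,\Pi_v,r,\Psi_v)=\gamma(s,\mathcal R_v,\Psi_v).$$

*Proof.* Let $S$ be a finite set of finite places containing $v$, outside of which all the data are unramified and the $L$-factors agree. Note that $\dim\mathcal R=\dim r$. The system $\det\mathcal R$ corresponds to a Hecke character. By (2.4), this character agrees with $(\omega_\Pi\circ\zeta_r)\delta_r$ at almost all places, and hence at all places. So Corollary 2.4 applies to $\Pi_w$ and $\mathcal R_w$ at every finite $w$. We use it with $\xi=\det\operatorname{Ad}_{\mathfrak n}$, whose degree $d$ on $r$ is positive.

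Let $\eta$ be a Hecke character of finite order. It is trivial at the infinite places, as these are complex. The representation $\Pi_\eta=\Pi\otimes(\eta\circ\xi)$ is globally generic and cuspidal. The system $\mathcal R\otimes\eta^d$ is pure, and has the same Hodge–Tate numbers as $\mathcal R$. It satisfies (1.2) with the same form, and with $\mu$ multiplied by the composite of $\eta^d$ and the transfer $G_{k^+}^{\rm ab}\to G_k^{\rm ab}$. The transfer of a complex conjugation is trivial, so $\mathcal R\otimes\eta^d$ is odd polarizable.

For finite $w$, put
$$u_w(\eta)=\frac{\gamma(s,\Pi_{\eta,w},r,\Psi_w)}{\gamma(s,\mathcal R_w\otimes\eta_w^d,\Psi_w)}.$$
If $w\notin S$, then $\Pi_{\eta,w}$ is a subquotient of a principal series, and $u_w(\eta)=1$ by Theorem 1.1(c). This holds even when $\eta_w$ is ramified.

Apply Theorem 1.1(e) to $\Pi_\eta$ and Theorem 1.4 to $\mathcal R\otimes\eta^d$, after adjoining to $S$ the places where $\eta$ ramifies. The partial $L$-functions agree, and the archimedean factors on both sides are independent of $\eta$. Dividing, we find that
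$$\prod_{w\in S}u_w(\eta)\quad\text{is independent of }\eta.\tag{3.1}$$

The components $\eta_w$, for $w\in S$, may be any prescribed characters of finite order [1, Chapter X, Theorem 5]. If all are highly ramified, the product (3.1) is $1$, by Corollary 2.4. If $\eta_v$ is trivial and the others are highly ramified, the product is $u_v(1)$. Thus $u_v(1)=1$. $\square$

## Section 4. Levi Subgroups of Linear Type

We return to a quasi-split group $G$ over $F$.

**Definition 4.1.** A Levi subgroup $M$ is of *linear type* if there is a closed embedding over $F$
$$f:M\longrightarrow H=\prod_j\operatorname{Res}_{F_j/F}GL_{n_j}$$
which induces an isomorphism of derived groups. Factors with $n_j=1$ are allowed.

After conjugating in $H(F)$, we assume that $f$ respects the splittings. Let ${}^Lf:{}^LH\to{}^LM$ be the dual map. An irreducible representation $\tau=\bigotimes\tau_j$ of $H(F)$ has a parameter $\operatorname{rec}(\tau)$, obtained from the $\operatorname{rec}(\tau_j)$ by Shapiro's lemma. The restriction $\tau\circ f$ is a finite sum of irreducible representations, and every irreducible representation of $M$ occurs in such a restriction [29]. The parameter of these constituents is ${}^Lf\circ\operatorname{rec}(\tau)$. If $\tau$ is generic, exactly one of them is $\psi$-generic.

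**Remark.** Suppose $G$ is semisimple and simply connected. Then $M$ is of linear type whenever its derived group is a product of groups $\operatorname{Res}_{F_j/F}SL_{n_j}$. Indeed, the standard representation of each factor extends to $M_{F_j}$, with a fundamental weight of $G$ as highest weight. Moreover, $M/M_{\rm der}$ is a product of tori $\operatorname{Res}_{F'/F}GL_1$. In particular, if $G$ is also split, every Levi subgroup of type $A$ is of linear type.

Assume now that $M$ is maximal and of linear type. Let $F_1/F$ be a finite Galois extension splitting $G$ and $H$, with group $\Gamma$.

**Lemma 4.2.** *There are a Galois extension $k_1^+/k^+$ of totally real fields, with group $\Gamma$, and an imaginary quadratic field $E$ in which $p$ splits, with the following properties. The field $k^+$ has a place with completion $F$, above which $k_1^+$ has a single place, with completion $F_1$. The degree $[k^+:\mathbb Q]$ is even, and $k^+E/k^+$ is unramified at all finite places.*

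*Proof.* Choose imaginary quadratic fields $E$ and $E'$, of coprime discriminants, in which $p$ splits. Then $EE'$ is unramified at all finite places over its real quadratic subfield $k_0$. By Krasner's lemma and weak approximation, there is a totally real Galois extension of $\mathbb Q$ which contains $k_0$ and has a completion containing $F_1$. In the corresponding decomposition group, take the subgroups fixing $F$ and $F_1$. Let $k^+$ and $k_1^+$ be their fixed fields. Since $p$ splits in $k_0$, we have $k_0\subset k^+$, and the assertions follow. $\square$

Put $k=k^+E$ and $k_1=k_1^+E$. Fix a place $v$ of $k$ above the given place of $k^+$, so that $k_v=F$. The split data and the action of $\Gamma=\operatorname{Gal}(k_1/k)$ define models of $G$, $P$, $H$ and $f$ over $k$, and $P$ remains maximal. The model of $H$ is $\prod_j\operatorname{Res}_{K_j/k}GL_{n_j}$, where $K_j=K_j^+E$ and $K_j^+\subset k_1^+$. Each $K_j$ has a single place $v_j$ above $v$. This place is split over $K_j^+$, and its completion is $F_j$.

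**Lemma 4.3.** *Let $\tau_j$ be a supercuspidal representation of $GL_{n_j}(F_j)$. There is a regular algebraic, conjugate self-dual, cuspidal representation $\Pi_j$ of $GL_{n_j}(\mathbb A_{K_j})$ whose component at $v_j$ is an unramified twist of $\tau_j$. Its dominant weights may be prescribed arbitrarily at the embeddings of $K_j$ extending a fixed embedding of $E$.*

*Proof.* Since $[K_j^+:\mathbb Q]$ is even, there is a unitary group $\mathsf U$ in $n_j$ variables for $K_j/K_j^+$ which is compact at infinity and quasi-split at all finite places. At the place below $v_j$ it is $GL_{n_j}(F_j)$. Let $(J_0,\rho_0)$ be a type for the inertial class of $\tau_j$ [3]. Let $\rho_\infty$ be the representation of the compact group $\mathsf U_\infty$ with the prescribed weights.

Choose a compact open subgroup $J'$ away from the given place, so small that $\mathsf U(K_j^+)$ meets $\mathsf U_\infty J_0J'$ trivially. The functions supported on $\mathsf U(K_j^+)\mathsf U_\infty J_0J'$ then contain the regular representation of this compact group. Hence some automorphic representation of $\mathsf U$ contains $\rho_\infty\otimes\rho_0$. Its component at the given place is an unramified twist of $\tau_j$.

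By Labesse [19, Corollaire 5.3], this representation has a base change to $GL_{n_j}(\mathbb A_{K_j})$ which is an isobaric sum of conjugate self-dual discrete representations. It is compatible with local base change at the infinite places and the split places. Being supercuspidal at $v_j$, it is cuspidal. $\square$

Let $\Pi_H=\bigotimes_j\Pi_j|\det|^{(1-n_j)/2}$. Let $\rho_j$ be an $\ell$-adic representation attached to $\Pi_j$ by Theorem 1.3. The representation $\operatorname{Ind}_{G_{K_j}}^{G_k}\rho_j$ is a sum of blocks of dimension $n_j$, which $G_k$ permutes through $\Gamma$. A choice of bases in the blocks gives a homomorphism
$$\rho:G_k\longrightarrow\hat H(\overline{\mathbb Q}_\ell)\rtimes\Gamma .$$
Fix $i$, and put $r'=r_i\circ{}^Lf$. This representation of $\hat H\rtimes\Gamma$ is defined over $\mathbb Q$.

**Lemma 4.4.** *For a suitable choice of the weights in Lemma 4.3, the representations $r'\circ\rho$ form a pure, regular, odd polarizable weakly compatible system $\mathcal R$.*

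*Proof.* The representation $r'\circ\rho$ is a direct summand of a sum of tensor products of the $\operatorname{Ind}\rho_j$, their duals, and representations of $\Gamma$. It is therefore semisimple and de Rham, and is unramified or crystalline outside a fixed finite set. The characteristic polynomials of Frobenius are given by rational expressions in those of the $\rho_j$, independent of $\ell$.

Fix an embedding $\iota$ of $k$. The Hodge–Tate numbers of the $\rho_j$ at the embeddings above $\iota$ form a cocharacter $h_\iota$ of the diagonal torus of $\hat H$. The Hodge–Tate numbers of $r'\circ\rho$ are the values on $h_\iota$ of the weights of $r'$. They are independent of $\ell$, so $\mathcal R$ is weakly compatible.

The weights of $r'$ are the images of distinct coroots under the embedding $f$, and so are distinct. Suppose $\iota$ extends the fixed embedding of $E$. By Lemma 4.3, $h_\iota$ may be any cocharacter which is strictly decreasing in each factor. These cocharacters are Zariski dense. We may thus choose $h_\iota$ so that the weights of $r'$ take distinct values on it. At the conjugate embedding the Hodge–Tate numbers are obtained from these by a reflection, by (4.2) below. Thus $\mathcal R$ is regular.

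Let $z$ be the central cocharacter of $\hat H$ given by $t\mapsto t^{n_j-1}$ in the factors indexed by $j$. It is fixed by $\Gamma$, so it defines an element of $X(M)_F$. Let $b$ be its degree on $r_i$, so that $r'(z(t))=t^b$. A power of each Frobenius element maps into $\hat H$, and $\rho_j$ is pure of weight $n_j-1$. Hence $\mathcal R$ is pure of weight $b$.

We now construct the polarization. Every complex conjugation fixes $k_1^+$. Hence $g$ and $cgc$ have the same image in $\Gamma$, for $g\in G_k$. Starting from the form on $\rho_j$, define a form on $\operatorname{Ind}\rho_j$ by making distinct blocks orthogonal, and setting
$$\langle g\otimes x,\ cgc\otimes y\rangle=\epsilon(g)^{1-n_j}\langle x,y\rangle .$$
This is well defined by (1.2). On the block of $g$, it is a multiple of $\langle x,\rho_j(g_0)y\rangle$, where $g_0=c\cdot g^{-1}cg\in G_{K_j}$. We have $cg_0c=g_0^{-1}$ and $\epsilon(g_0)=1$. So (1.2) shows that $\rho_j(g_0)$ is self-adjoint, and our form is symmetric. Using orthonormal bases in the blocks, we obtain
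$$\rho(cgc)=\vartheta(\rho(g))\,z(\epsilon(g))^{-1},\tag{4.1}$$
where $\vartheta$ is the transpose inverse on $\hat H$ and the identity on $\Gamma$.

Let $\mathcal K$ be the compact subgroup of $\hat H(\mathbb C)\rtimes\Gamma$ generated by $\Gamma$ and the standard unitary groups. On $\mathcal K$, the automorphism $\vartheta$ is complex conjugation. Since $r'$ is defined over $\mathbb R$, there is a $\mathcal K$-invariant positive hermitian form on its space which is real on real vectors. The associated bilinear form is symmetric and non-degenerate. It satisfies $\langle r'(x)v_1,r'(\vartheta x)v_2\rangle=\langle v_1,v_2\rangle$ for $x\in\mathcal K$, and hence for all $x$, by Zariski density. Transporting it to $\overline{\mathbb Q}_\ell$ and using (4.1), we find
$$\langle r'\rho(g)v_1,\ r'\rho(cgc)v_2\rangle=\epsilon(g)^{-b}\langle v_1,v_2\rangle .\tag{4.2}$$
This is (1.2) with $\mu=\epsilon^{-b}\omega_{k/k^+}^{\,b+1}$, where $\omega_{k/k^+}$ is the quadratic character of $k/k^+$. The value of $\mu$ on any complex conjugation is $-1$. $\square$

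**Theorem 4.5.** *Let $G$ be a quasi-split connected reductive group over $F$, and $M$ a maximal Levi subgroup of linear type. Let $\tau$ be an irreducible generic representation of $H(F)$, and $\sigma$ the $\psi$-generic constituent of $\tau\circ f$. Put $\varphi={}^Lf\circ\operatorname{rec}(\tau)$. Then, for every $i$,*
$$\gamma(s,\sigma,r_i,\psi)=\gamma(s,r_i\circ\varphi,\psi).$$
*If $\tau$ is tempered, then also*
$$L(s,\sigma,r_i)=L(s,r_i\circ\varphi),\qquad\varepsilon(s,\sigma,r_i,\psi)=\varepsilon(s,r_i\circ\varphi,\psi).$$

*Proof.* Suppose first that $\tau$ is supercuspidal. Choose $\Pi_H$ and $\mathcal R$ as in Lemmas 4.3 and 4.4. Since $k$ is dense in $F$, there is a character $\Psi$ with $\Psi_v(x)=\psi(b'x)$, where $b'$ is as close to $1$ as we like. Both sides of the desired identity are unchanged by this substitution. Both also behave in the same way under unramified twists, by Theorem 1.1(d). So we may assume that $\psi=\Psi_v$ and $\tau=\Pi_{H,v}$.

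The map $f$ identifies $U_M$ with the standard maximal unipotent subgroup of $H$. Thus the forms in $\Pi_H$ pull back to cusp forms on $M(\mathbb A_k)$ with a fixed central character. Since $\Pi_H$ is generic, the $\Psi$-Whittaker coefficient does not vanish on this space. Choose an irreducible summand $\Pi$ on which it is non-zero.

Each $\Pi_w$ is a $\Psi_w$-generic constituent of $\Pi_{H,w}\circ f$. In particular, $\Pi_v=\sigma$. By Theorem 1.3, $L(s,\Pi_w,r_i)=L(s,\mathcal R_w)$ for almost all $w$. As $k_1$ has a single place above $v$, the same theorem gives $\mathcal R_v=r_i\circ\varphi$. The identity now follows from Theorem 3.1.

In general, $\tau$ embeds in a representation induced from a supercuspidal representation $\tau_1$ of a standard Levi subgroup $H_1$. The group $M_1=f^{-1}(H_1)$ is of linear type. The representation $\sigma$ embeds in the one induced from a constituent $\sigma_1$ of $\tau_1\circ f$, and $\sigma_1$ is necessarily $\psi$-generic. By Theorem 1.1(b), $\gamma(s,\sigma,r_i,\psi)$ is a product of factors of $\sigma_1$, taken in groups where $M_1$ is maximal. These are Artin factors, by the first case. On the other hand, $r'\circ\operatorname{rec}(\tau)$ and $r'\circ\operatorname{rec}(\tau_1)$ have the same semisimplification on $W_F$. This proves the equality of $\gamma$-factors.

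Finally, let $\tau$ be tempered. By definition [25, §7], $L(s,\sigma,r_i)^{-1}$ is the polynomial in $q^{-s}$, with constant term $1$, having the same zeros as $\gamma(s,\sigma,r_i,\psi)$. The poles of $L(s,r_i\circ\varphi)$ have $\operatorname{Re}s\leq0$, while those of $L(1-s,r_i^\vee\circ\varphi)$ have $\operatorname{Re}s\geq1$. So these do not cancel, and the Artin $L$-factor has the same description. The $L$-factors therefore agree, and then so do the $\varepsilon$-factors. $\square$

For arbitrary irreducible $\tau$, the analytic factors are defined from the tempered ones by the Langlands classification. The Artin factors satisfy the same product formulas, so all three equalities extend to this case.

**Corollary 4.6.** *Let $M$ be any standard Levi subgroup of linear type, and let $\tau$ be tempered. Then Shahidi's normalizing factors [25, §7] for the standard intertwining operators of $\operatorname{Ind}_P^G\sigma$ are equal to Langlands' normalizing factors, formed from the Artin $L$- and $\varepsilon$-factors of $\varphi$.*

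*Proof.* Both are products over the reduced roots made negative by the Weyl element. Apply Theorem 4.5 to each of the corresponding groups in which $M$ is maximal. $\square$

Thus, when $\tau$ is in the discrete series, the Whittaker normalization of the operators representing the $R$-group [16] can be computed from $\varphi$.

**Example.** Let $G$ be split and simply connected of type $E_n$, with $n=6$, $7$ or $8$, and let $M$ have derived group $SL_n$. We may take $H=GL_n\times GL_1$. Up to duality and a twist, $r_1\circ{}^Lf$ is the exterior cube. Therefore, for every irreducible representation $\pi$ of $GL_n(F)$ and every character $\chi$ of $F^\times$,
$$\varepsilon(s,\pi\otimes\chi,\Lambda^3\otimes\mathrm{std},\psi)=\varepsilon(s,\Lambda^3\operatorname{rec}(\pi)\otimes\chi,\psi),$$
and likewise for the $L$- and $\gamma$-factors. Other Levi subgroups of these three groups give the same conclusion for $\Lambda^2\otimes\mathrm{std}$ on $GL_5\times GL_k$ with $k\leq4$, on $GL_6\times GL_2$, and on $GL_7\times GL_2$. The group $F_4$ gives it for $\mathrm{Sym}^2\otimes\mathrm{std}$ on $GL_3\times GL_2$. $\square$
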